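# Grothendieck duality for algebraic stacks without compactification or tameness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Hashimoto's equivariant twisted inverse $f^!$ to all pseudo-coherent morphisms of algebraic stacks and to arbitrary small diagrams. We then determine when it satisfies duality. Over a Noetherian base with quasi-affine diagonal, $f^!$ has a left adjoint $f_!$ exactly when the higher direct images of $f$ preserve coherence. As a consequence, this finiteness condition is stable under Noetherian base change, with no hypothesis on cohomological dimension. For every proper morphism, tame or wild, we compare $f_!$ with $Rf_*$ by a norm map and identify its cone. This gives Serre duality on every proper algebraic stack over a field.

## 1. Introduction

We write $D(X)$ for the ∞-category of quasi-coherent complexes on an algebraic stack $X$, and $D^+(X)$ for its locally bounded below part. Functors are derived unless stated otherwise. Noetherian stacks are quasi-compact and quasi-separated.

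### Previous results

Hashimoto [Has] constructed $f^!$ for cartesian morphisms of finite ordered diagrams with flat arrows, the schemes being separated and of finite type over a Noetherian base. He proved flat base change and duality for proper morphisms. This treats the representable maps $[X/G]\to[Y/G]$, but not $[X/G]\to Y$. The main later results are these.

* Neeman [Ne] constructed $f^!$, even on unbounded complexes, for a class of Noetherian stacks. His morphisms must be separated, compactifiable and *concentrated* (universally of finite cohomological dimension). Nironi [Ni] studied Deligne–Mumford stacks, and Hall–Priver [HP, Theorem 3.1] treated proper tame morphisms of finite Tor-dimension. Neeman points out in [Ne, §1] that his theory cannot apply to $B(\mathbb Z/p)\to\operatorname{Spec}\mathbb F_p$, because $f_*$ has no right adjoint. He calls the extension to such morphisms a challenge.
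* There are exceptional pullbacks on larger categories: ind-coherent sheaves in characteristic zero [GR], and the solid modules of Clausen and Scholze [CS, Ma, Sch]. General six-functor formalisms extend to stacks by Heyer–Mann [HM].
* A finite type morphism of Noetherian stacks is *cohomologically proper* if all $R^if_*$ preserve coherence. It is *universally* so if this holds after every Noetherian base change [AHL, Definition 2.1]. Halpern-Leistner–Preygel [HLP, Proposition 2.4.7] and Hall–Li [HL, Theorem 5.3] proved base change theorems for this property. They require $f$ to be concentrated or, in [HL], a twist by a relatively compact complex.

### Results

A morphism is *pseudo-coherent* if, smooth-locally, it has the form $A\to A[x_1,\dots,x_n]\twoheadrightarrow B$ with $B$ a pseudo-coherent $A[x_1,\dots,x_n]$-module. Over a locally Noetherian base this means locally of finite type. In Theorem A we allow derived stacks. Squares

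$$\begin{array}{ccc}X'&\xrightarrow{g'}&X\\ {\scriptstyle f'}\downarrow&&\downarrow{\scriptstyle f}\\ Y'&\xrightarrow{g}&Y\end{array}\tag{1}$$

are cartesian in the derived sense. Every Tor-independent cartesian square of ordinary stacks is of this kind.

**Theorem A.** For pseudo-coherent morphisms $f:X\to Y$ of algebraic stacks there are exact functors $f^!:D^+(Y)\to D^+(X)$, coherently compatible with composition, with the following properties.

1. For an open immersion, $f^!=f^*$. For a smooth morphism, $f^!=f^*(-)\otimes\omega_f$ with $\omega_f$ a shifted line bundle. For a closed immersion, or a proper representable morphism of Noetherian stacks, $f^!$ is right adjoint to $f_*$.
2. In (1), $g'^*f^!\simeq f'^!g^*$ if $g$ has locally finite Tor-dimension. Also $f^!g_*\simeq g'_*f'^!$ if $g$ is quasi-compact and quasi-separated.
3. The functor $f^!$ commutes with filtered colimits in $D^{\ge0}$. If $X$ is quasi-compact, then $f^!D^{\ge0}\subset D^{\ge-d}$ for some $d$. In the Noetherian case $f^!$ preserves $D^+_{\rm coh}$.
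4. Let $f_\bullet:X_\bullet\to Y_\bullet$ be a cartesian pseudo-coherent morphism of diagrams indexed by any small category. There is a functor $f_\bullet^!$ on homotopy coherent systems $(G_i\in D^+(Y_i),\ Y_\phi^*G_i\to G_j)$, with $(f_\bullet^!G)_i=f_i^!G_i$. If $Y_\bullet$ has flat arrows, it preserves the systems whose structure maps are invertible.

By (1), $f^!$ is the classical functor for separated finite type maps of Noetherian schemes.

Say that a finite type morphism of Noetherian stacks **satisfies duality** if there are a functor $f_!:D(X)\to D(Y)$ and a natural isomorphism

$$\operatorname{RHom}_Y(f_!F,G)\simeq\operatorname{RHom}_X(F,f^!G),\qquad F\in D(X),\ G\in D^+(Y).$$

**Theorem B.** Let $f:X\to Y$ be a finite type morphism of Noetherian stacks. Consider the conditions:

* (a) $f$ is cohomologically proper;
* (b) $f$ satisfies duality;
* (c) $f$ is universally cohomologically proper.

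Then (c)⇒(b)⇒(a). If $Y$ has quasi-affine diagonal, all three are equivalent.

Under (b), the functor $f_!$ is unique and preserves colimits and $D^-_{\rm coh}$. Moreover

$$f_*\mathcal Hom(F,f^!G)\simeq\mathcal Hom(f_!F,G),\qquad F\in D^-_{\rm coh}(X),\ G\in D^+(Y).\tag{2}$$

Thus every proper morphism satisfies duality, by the finiteness theorem [Ol, Theorem 1.2]. So does $[\operatorname{Spec}R/G]\to\operatorname{Spec}R^G$, for $G$ reductive and $R$ of finite type over a field of any characteristic (see [AHL, §2]).

**Theorem C.** Let $f:X\to Y$ be a proper morphism of Noetherian stacks. There is a natural norm map $N_F:f_!F\to f_*F$ for $F\in D^+(X)$. It is invertible if $f$ is tame. Suppose now that $Y$ is affine.

1. Let $P$ be perfect. Then $N_{P\otimes F}$ is invertible for all $F\in D^+(X)$ if and only if $P$ is compact in $D(X)$. In particular, $N$ is invertible if and only if $f$ is tame.
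2. Let $\mathcal T\subset D^b_{\rm coh}(X)$ be the thick subcategory generated by all $q_*E$, where $q:W\to X$ is proper, $W$ is a scheme, and $E\in D^b_{\rm coh}(W)$. Put
$$\widehat H^i(X,F)=\operatorname{Hom}_{D^b_{\rm coh}(X)/\mathcal T}(\mathcal O_X,F[i]).$$
Then $H^i(\operatorname{cone}N_F)\cong\widehat H^i(X,F)$ for $F\in D^b_{\rm coh}(X)$.

Over a field $k$, Theorem B shows that $H^i(f_!F)$ is finite-dimensional with dual $\operatorname{Ext}^{-i}(F,f^!k)$. This gives the following.

**Corollary (Serre duality).** Let $X$ be any proper algebraic stack over $k$, and put $\omega_X=f^!k$. For $F\in D^b_{\rm coh}(X)$ there is a natural exact sequence

$$\cdots\to\operatorname{Ext}^{-i}(F,\omega_X)^\vee\to H^i(X,F)\to\widehat H^i(X,F)\to\operatorname{Ext}^{-i-1}(F,\omega_X)^\vee\to\cdots.$$

For tame $X$ the groups $\widehat H^i$ vanish. For $X=BG$ with $G$ a finite group, the three terms are group homology, group cohomology and Tate cohomology.

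### What is new

Theorem A is a short deduction from the solid formalism and may not surprise experts. Like Hashimoto's main results, it concerns bounded below complexes. On his diagrams it agrees with his functor on each component; I do not compare the gluing data.

The main contributions are Theorems B and C, which to my knowledge are new. They require no dualizing complex, no bound on Krull or cohomological dimension, and no condition on the stabilizers of $X$. The key to Theorem B is Proposition 3.1.

Several ideas are borrowed. Studying Ext functors through their compatibility with products and Noetherian approximation follows Hall [Ha], who treated proper morphisms. Left adjoints to $f^*$ are studied in [HLP]. The abstract norm map is that of [Sch, HM]. The nilpotence argument uses Mathew's notion of descendability, as in [BS]. Defining Tate cohomology by a Verdier quotient goes back to Buchweitz and Rickard.

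## 2. The twisted inverse

### 2.1. Cited results

We work in a fixed universe. For an animated ring $A$, let $\mathcal D(A)=D((A,A)_\blacksquare)$ be the category of solid modules. The following facts are from [CS, Lectures VIII–XI], [Ma, §2.9] and [Sch, Lecture IX]; see also [RC, §§5–7]. For descent see [Mi].

**(S1)** $\mathcal D(A)$ has a left and right complete t-structure. It contains $D(A)$ as the full subcategory of *discrete* objects, namely those whose condensed cohomology groups are discrete. The inclusion is t-exact and symmetric monoidal, preserves colimits, and commutes with extension and restriction of scalars. Restriction of scalars is t-exact.

**(S2)** $\mathcal D$ is a six-functor formalism satisfying smooth descent, in which finite type maps of affine derived schemes are !-able. We write $f^\blacksquare_!\dashv f^!$ for the exceptional functors.

**(S3)** Smooth maps of derived schemes of relative dimension $n$ are $\mathcal D$-smooth, with $f^!\mathcal O=\Omega^n[n]$. Closed immersions and projective spaces are $\mathcal D$-proper.

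We also use these general facts from [HM, Theorem 3.4.11 and §§4.5–4.7]; see also [Sch, Lectures V–VI].

**(F1)** The formalism extends to étale stacks, with $\mathcal D(X)=\lim_{\operatorname{Spec}A\to X}\mathcal D(A)$. Being !-able can be checked after all pullbacks to affines, and on a universal !-cover of the source. In (1), with $f$ !-able, we have $g^*f_!^\blacksquare\simeq f'^\blacksquare_!g'^*$, hence $f^!g_*\simeq g'_*f'^!$. Adjunction gives exchange maps, compatible with pasting of squares:

$$\beta:g'^*f^!\to f'^!g^*,\qquad \epsilon:f^\blacksquare_!g'_*\to g_*f'^\blacksquare_!.$$

**(F2)** If $u$ is $\mathcal D$-smooth, then $u^!=u^*(-)\otimes\omega_u$, where $\omega_u$ is invertible and compatible with base change. The functor $u^*$ commutes with limits and internal Hom. The map $\beta$ is invertible if $f$ or $g$ is $\mathcal D$-smooth. A family of $\mathcal D$-smooth maps with jointly conservative pullbacks is a universal !-cover. Being $\mathcal D$-smooth is local on the target, and local on the source for such covers.

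**(F3)** Being $\mathcal D$-proper is stable under composition and base change, and is local on the target. If $g$ is $\mathcal D$-proper, then $g_!^\blacksquare\simeq g_*$ and $\epsilon$ is invertible. If the diagonal $\Delta$ of $f$ is $\mathcal D$-proper, there is a norm

$$N^\blacksquare:\ f^\blacksquare_!=f^\blacksquare_!\mathrm{pr}_{1*}\Delta_*\xrightarrow{\ \epsilon\ }f_*\mathrm{pr}^\blacksquare_{2!}\Delta_*\simeq f_*\mathrm{pr}^\blacksquare_{2!}\Delta^\blacksquare_!=f_*.$$

In that case $f$ is $\mathcal D$-proper if and only if $N^\blacksquare$ is invertible.

### 2.2. Discrete objects on stacks

For an algebraic stack, $D(X)$ is a full subcategory of $\mathcal D(X)$. Both satisfy smooth descent, so discreteness can be checked on a smooth cover.

Every morphism $f:X\to Y$ locally of finite type is !-able. If $f$ is smooth, it is $\mathcal D$-smooth and $\omega_f$ is a discrete shifted line bundle. To prove this, treat in turn affine morphisms, morphisms with affine diagonal, representable morphisms, and all morphisms. We may assume $Y$ affine, and the first case is (S2) and (S3). In the other cases cover $X$ by smooth maps $u:U\to X$ with $U$ affine. Each $u$ belongs to the preceding case, so these maps form a universal !-cover. Now apply (F1), (F2) and the formula $\omega_{fu}=u^*\omega_f\otimes\omega_u$.

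**Lemma 2.1.** Compute all operations in $\mathcal D$.

1. If $P\in D(X)$ is pseudo-coherent and $G\in D^+(X)$, then $\mathcal Hom(P,G)\in D^+(X)$. Its formation commutes with pullbacks of finite Tor-dimension and with filtered colimits of objects $G\in D^{\ge0}$.
2. If $g$ is quasi-compact and quasi-separated, then $g_*$ preserves $D^+$ and agrees there with the usual direct image.
3. For $K\in D(X)$ we have $K\simeq\lim_n\tau^{\ge-n}K$.

*Proof.* By (F1) and (F2), the assertions are smooth-local on $X$, respectively on the target of $g$. So assume these are affine.

(1) Choose perfect complexes $P_n\to P$ with cones in $D^{\le-n}$. If $G\in D^{\ge0}$, the fibre of $\mathcal Hom(P,G)\to P_n^\vee\otimes G$ lies in degrees $\ge n$. In any fixed degree, all the claims therefore reduce to the case of a perfect complex.

(2) We show that $g_*$ carries $D^{\ge0}$ into $D^{\ge0}$. For affine source this is (S1). In general use the Čech nerve of an affine smooth cover and the four-step induction above. A totalization of discrete objects in degrees $\ge0$ is discrete, since each cohomology group is computed by a finite partial totalization. Agreement with the usual direct image follows by adjunction.

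(3) This is left completeness. ∎

### 2.3. Proof of Theorem A

We show that the solid functor $f^!$ preserves $D^+$. Its restriction then inherits compatibility with composition.

Choose affine smooth charts $u:U\to X$ and $v:V\to Y$ with $fu=v\pi i$. Here $\pi:\mathbb A^n_V\to V$ is the projection, and $i:U\to\mathbb A^n_V$ is a closed immersion with $i_*\mathcal O_U$ pseudo-coherent. Since $i^\blacksquare_!=i_*$, we have

$$i_*(u^*f^!G\otimes\omega_u)\simeq\mathcal Hom\big(i_*\mathcal O_U,\ (v\pi)^*G\otimes\omega_{v\pi}\big).\tag{3}$$

Lemma 2.1 and (S1) give $f^!G\in D^+(X)$. Formula (3) also proves part 3.

Part 1 follows from §2.2 and (S3), except for proper representable morphisms, which are treated in Lemma 5.3. That case is not used in §§3–4. For an open immersion, base change along itself gives $\omega_f=\mathcal O$.

The second formula of part 2 follows from (F1) and Lemma 2.1(2). For the first, $\beta$ is invertible when either morphism is smooth. By pasting with charts we may therefore assume that $Y$, $Y'$ and $X$ are affine, and then that $f$ is a closed immersion. After applying $f'_*$, the map $\beta$ becomes

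$$g^*\mathcal Hom(f_*\mathcal O,G)\to\mathcal Hom(g^*f_*\mathcal O,g^*G).$$

This is invertible by Lemma 2.1(1).

For part 4, the six-functor formalism makes the $f^\blacksquare_{i!}$ a natural transformation from $i\mapsto\mathcal D(X_i)$ to $i\mapsto\mathcal D(Y_i)$. Their right adjoints assemble into a relative right adjoint between the associated cocartesian fibrations, by the dual of [Lu, Proposition 7.3.2.6]. Apply it to sections. The resulting system has components $f_i^!G_i\in D^+(X_i)$ and structure maps

$$X_\phi^*f_i^!G_i\xrightarrow{\beta}f_j^!Y_\phi^*G_i\to f_j^!G_j.$$

The last assertion follows from part 2. ∎

## 3. Complexes of free modules

Let $A$ be a Noetherian ring. In this section tensor products are **underived**. Call a complex $C$ *admissible* if:

* it is a bounded below complex of free $A$-modules, with chosen bases;
* every $H^i(C)$ is finitely generated;
* the matrix entries of each differential lie in a finitely generated subring of $A$, which may depend on the differential.

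**Proposition 3.1.** If $C$ is admissible, the functors $T^i(G)=H^i(C\otimes_AG)$ on $A$-modules commute with arbitrary products.

*Proof.* For any bounded below complex $C$ of flat modules, the $T^i$ form a cohomological δ-functor. They commute with filtered colimits and flat base change. For a bounded complex $K$ there is a spectral sequence

$$E_2^{ab}=T^a(H^bK)\Rightarrow H^{a+b}(C\otimes K).\tag{4}$$

For a prime $\mathfrak q$ put $e_C(\mathfrak q)=\inf\{i:T^i(\kappa(\mathfrak q))\ne0\}\in\mathbb Z\cup\{\infty\}$.

**Step 1: $T^i$ preserves finite generation.** Suppose not. Choose a prime $\mathfrak p$ maximal such that some $T^i(A/\mathfrak p)$ is not finitely generated, and take $i$ minimal for this $\mathfrak p$. All $T^a$ take finitely generated values on finitely generated torsion $A/\mathfrak p$-modules. Hence, if $M$ is a finitely generated $A/\mathfrak p$-module of positive rank, $T^a(M)$ is finitely generated exactly when $T^a(A/\mathfrak p)$ is.

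Let $K$ be the cohomological Koszul complex on generators of $\mathfrak p$. Let $t$ be minimal such that $H^tK$ has positive rank over $A/\mathfrak p$. In (4), the terms with $a<i$ or $b<t$ are finitely generated, and $E_2^{it}$ is not. So $H^{i+t}(C\otimes K)$ is not finitely generated. This is impossible, since $K$ is a finite complex of finite free modules.

**Step 2: vanishing criteria.** The following hold for every bounded below flat complex $C$.

(i) *If $e_C(\mathfrak q)>m$ for all $\mathfrak q$, then $T^i=0$ for $i\le m$.* The first nonzero $T^i$ is left exact. If it killed every $\kappa(\mathfrak q)$, it would kill every $A/\mathfrak q$, hence every module.

(ii) *Let $(A,\mathfrak m)$ be local of depth $t$. If $H^i(C)$ is zero for $i\le m$ and free for $i\le m+t$, then $e_C(\mathfrak m)>m$.* Let $K$ be the cohomological Koszul complex on generators of $\mathfrak m$. Its cohomology is killed by $\mathfrak m$ and starts in degree $t$. By (4), the cohomology of $C\otimes K$ starts exactly in degree $e_C(\mathfrak m)+t$. Filtering $C$ by its truncations shows that this cohomology vanishes in degrees $\le m+t$.

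(iii) *A quasi-isomorphism of bounded below flat complexes remains one after tensoring with any module.* Apply (ii) at every prime, and then (i), to its cone.

**Step 3: the local case.** Let $(A,\mathfrak m,k)$ be local with completion $B$. Let $\widehat C$ be the termwise completion of $C_B=C\otimes B$. Its terms are flat.

The map $C_B\to\widehat C$ is a quasi-isomorphism. Indeed, $C_B$ has finitely generated cohomology, so it is derived complete. Thus $C_B\simeq R\lim_n C_B\otimes K_n$, where $K_n$ is the homological Koszul complex on the $n$th powers of generators of $\mathfrak m$. The higher homology of the tower $(K_n)$ is pro-zero. By (4), the limit is therefore $R\lim_n C_B\otimes H_0(K_n)=\widehat C$.

Split $C^i\otimes k$ into the boundaries, a complement $H^i$ to them in the cycles, and a complement $L^i$ to the cycles. Lift bases of $H^i$ and $L^i$ to $C^i$. These lifts, together with the differentials of the lifts for $L^{i-1}$, form a topological basis of $\widehat C^i$. The lifts for the $L^i$ and their differentials topologically span a contractible subcomplex. The quotient $P$ has $P^i$ free of rank $\dim T^i(k)$, which is finite by Step 1. By Step 2(iii),

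$$T^i(G)\cong H^i(P\otimes_BG)\quad\text{for all $B$-modules }G.\tag{5}$$

We draw two conclusions. First, $P^i=0$ for $i<e_C(\mathfrak m)$. By faithful flatness,

$$e_C(\mathfrak q)\ge e_C(\mathfrak m)\quad\text{for every prime }\mathfrak q\subset\mathfrak m.\tag{6}$$

Second, *if $T^i=0$ for $i<0$, then $T^0\cong\operatorname{Hom}_A(M,-)$ with $M$ finitely generated.* On $B$-modules this follows from (5), with $M_B=\operatorname{coker}((P^1)^\vee\to(P^0)^\vee)$.

To pass to $A$, we show that such corepresentability descends along any faithfully flat map $A\to B$. Both pullbacks of $M_B$ to $B\otimes_AB$ corepresent $T^0$ on modules over that ring. Yoneda's lemma gives a descent datum, so $M_B=M\otimes B$ with $M$ finitely generated. Since $T^0$ is left exact, the universal element descends to $T^0(M)$. The resulting map $\operatorname{Hom}_A(M,G)\to T^0(G)$ is invertible after tensoring with $B$, hence invertible.

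**Step 4: $U_m=\{\mathfrak q:e_C(\mathfrak q)>m\}$ is open.** Now $A$ is again arbitrary. By (6), $U_m$ is stable under generization. By Nagata's criterion [Mat, Theorem 24.2], it suffices to show that $U_m$ contains a nonempty open subset of $V(\mathfrak p)$ for each $\mathfrak p\in U_m$. By Step 1 we may replace $A$ by $A/\mathfrak p$. Then $A$ is a domain and $H^i(C)$ is torsion for $i\le m$.

Choose a finitely generated subring $A_0$ containing the entries of the differentials $d^i$ for $i\le m$. Put $r=\dim A_0<\infty$. After inverting one nonzero element of $A$, the module $H^i(C)$ is zero for $i\le m$ and free for $i\le m+r$.

Let $\mathfrak q$ be any prime of this localization, and put $\mathfrak q_0=\mathfrak q\cap A_0$. Choose $\mathfrak q'\subset\mathfrak q$ minimal over $\mathfrak q_0A$. Then $\mathfrak q'\cap A_0=\mathfrak q_0$, and $\operatorname{ht}\mathfrak q'\le r$ by [Mat, Theorem 15.1]. Step 2(ii) gives $\mathfrak q'\in U_m$. But membership of $\mathfrak q$ and of $\mathfrak q'$ in $U_m$ both amount to exactness of the same sequence of matrices over $\kappa(\mathfrak q_0)$. Hence $\mathfrak q\in U_m$.

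**Step 5: removing the lowest functor.** Shift so that $T^i=0$ for $i<0$. Let $M$ be finitely generated, let $\xi\in T^0(M)$, and let $Q\to M$ be a resolution by finite free modules.

Lift a cycle representing $\xi$ to $z_0\in C^0\otimes Q_0$. By exactness we can choose successively $z_i\in C^i\otimes Q_i$ with $(d\otimes1)z_i=(1\otimes\partial)z_{i+1}$. These elements define a chain map $Q^\vee\to C$. Its cone $C_\xi$ is admissible, since each $z_i$ has finitely many coefficients. There is an exact sequence

$$\cdots\to\operatorname{Ext}^i(M,G)\to T^i(G)\to T_\xi^i(G)\to\operatorname{Ext}^{i+1}(M,G)\to\cdots.$$

The pair $(M,\xi)$ corepresents $T^0$ if and only if $T^i_\xi=0$ for $i\le0$. One direction is immediate. Conversely, suppose it corepresents $T^0$. Then $T^i_\xi=0$ for $i<0$, so $T^0_\xi$ is left exact. It embeds in $\operatorname{Ext}^1(M,-)$, so it kills injective modules and is zero.

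For each prime $\mathfrak q$, Step 3 and clearing denominators give a pair $(M,\xi)$ that corepresents $T^0$ over $A_{\mathfrak q}$. Step 4 and Step 2(i), applied to $C_\xi$, show that it does so over some $A_s$ with $s\notin\mathfrak q$. Apply the descent argument of Step 3 to a finite cover by such open sets. We obtain a pair that corepresents $T^0$ over $A$.

**Step 6.** For a family $(G_j)$, consider the cone of $C\otimes\prod G_j\to\prod(C\otimes G_j)$. Replacing $C$ by $C_\xi$ does not change its cohomology, because $Q^\vee$ has finite free terms. By Step 5, repeated replacements make $T^i$ vanish below any prescribed degree. The cone is therefore acyclic. ∎

## 4. Proof of Theorem B

We use two standard facts about Noetherian stacks. Every quasi-coherent sheaf is the union of its coherent subsheaves, and cohomology commutes with filtered colimits in $D^{\ge0}$.

Products are taken in $D$; they preserve $D^{\ge0}$. For a family $G_j\in D^{\ge0}(Y)$ put

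$$\Phi_f(G_\bullet)=\operatorname{cone}\Big(f^!\prod G_j\to\prod f^!G_j\Big)\in D^{\ge-d-1}(X).$$

Say that $f$ has **property (P)** if $\Phi_f$ always vanishes. We also use this notion for Noetherian derived stacks.

**Lemma 4.1.** A morphism $f$ satisfies duality if and only if it has (P). In that case the last assertions of Theorem B hold. Moreover, there is a natural map $\rho:f^\blacksquare_!F\to f_!F$ that induces an isomorphism on $\operatorname{RHom}(-,G)$ for all $G\in D^+(Y)$.

*Proof.* Duality implies (P) by Yoneda's lemma. Assume (P). Then $f^!:D^{\ge n}(Y)\to D(X)$ preserves limits and filtered colimits, so it has a left adjoint $L_n$. We have $\tau^{\ge n+1}L_n=L_{n+1}$.

The category $D(Y)$ is left complete, by descent from the affine case. So there is a functor $f_!$ with $\tau^{\ge n}f_!=L_n$. It satisfies duality, and this formula also proves uniqueness. The universal maps $f_!^\blacksquare F\to L_nF$ give $\rho$, by Lemma 2.1(3). Maps to objects of $D^+(Y)$ detect isomorphisms in $D(Y)$, so $f_!$ preserves colimits. Theorem A(3) gives

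$$f_!D^{\le0}\subset D^{\le d}.\tag{7}$$

Let $F\in D^-_{\rm coh}(X)$, and let $v:V\to Y$ be smooth with $V$ affine. For $H\in D^+(V)$, Theorem A(2) gives

$$\operatorname{RHom}(v^*f_!F,H)=\operatorname{RHom}(F,f^!v_*H)=\operatorname{RHom}(F_V,f_V^!H).$$

The right side commutes with uniformly bounded below filtered colimits in $H$. So the bounded above complex $v^*f_!F$ is almost perfect, and has coherent cohomology [Lu, Proposition 7.2.4.17].

Finally, $\rho$ induces

$$\mathcal Hom(f_!F,G)\to\mathcal Hom(f^\blacksquare_!F,G)\simeq f_*\mathcal Hom(F,f^!G).$$

Both ends are discrete by Lemma 2.1. On sections over $V$ this map is $\operatorname{RHom}(\rho,v_*v^*G)$, which is invertible. This proves (2). ∎

**Lemma 4.2.**

1. If $f$ has (P), so does its restriction to a closed substack of $X$.
2. Property (P) is preserved by ordinary base change along affine morphisms of Noetherian stacks.
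3. Let $v:V\to Y$ be a smooth surjection with $V$ affine. If $f_V$ has (P), so does $f$.

*Proof.* (1) For a closed immersion $i$, the functor $i^!$ is a right adjoint.

(2) In (1), we have $g'_*f'^!=f^!g_*$. Both direct images preserve products, and $g'_*$ is conservative. So the derived base change has (P). The ordinary base change is a closed substack of it.

(3) Since $f^!v_*=v'_*f_V^!$, the functor $\Phi_f$ vanishes on the family $(v_*v^*G_j)$. The cones $G'_j$ of $G_j\to v_*v^*G_j$ again lie in $D^{\ge0}$, and $\Phi_f(G_\bullet)\simeq\Phi_f(G'_\bullet)[-1]$. Iterating, $\Phi_f(G_\bullet)$ lies in $D^{\ge n}$ for every $n$. ∎

**Proposition 4.3.** Let $Y=\operatorname{Spec}A$. Suppose that $\operatorname{Ext}^i_X(F,f^!A)$ is finitely generated for all $i$ and all coherent $F$. Then $f$ has (P).

*Proof.* By truncation and the uniform lower bound on $\Phi_f$, it suffices to treat a family of $A$-modules $G_j$. Suppose that $\Phi=\Phi_f(G_\bullet)$ is nonzero. Let $m$ be its lowest cohomological degree, and choose a nonzero coherent subsheaf $F\subset\mathcal H^m\Phi$. Then $\operatorname{Ext}^m(F,\Phi)\ne0$.

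By standard limit arguments [Ry, Appendix B], the pair $(X,F)$ is the ordinary base change of a pair $(X_0,F_0)$ of finite presentation over a finitely generated subring of $A$. Choose a polynomial ring $A_0=\mathbb Z[x_1,\dots,x_n]$ surjecting onto that subring, and let $f_0:X_0\to\operatorname{Spec}A_0$ be the structure map.

Let $f':X'\to\operatorname{Spec}A$ be the derived base change of $f_0$, and let $E$ be the derived pullback of $F_0$ to $X'$. The classical truncation of $X'$ is a pseudo-coherent closed immersion $i:X\to X'$. We have $E\in D^{\le0}_{\rm coh}(X')$ and $\mathcal H^0E=F$.

For an $A_0$-module $G$ put $T_0(G)=\operatorname{RHom}(F_0,f_0^!G)$. The canonical map

$$T_0(A_0)\otimes^L_{A_0}G\to T_0(G)$$

is invertible for finitely generated $G$, since these modules are perfect. By filtered colimits it is invertible for all modules.

Since $A_0$ has finite global dimension, $T_0(A_0)$ is represented by a bounded below complex $C_0$ of free modules, and $C_0\otimes G$ computes the derived tensor product. Put $C=C_0\otimes_{A_0}A$. Theorem A(2) gives, naturally in the $A$-module $G$,

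$$\operatorname{Ext}^a_{X'}(E,f'^!G)\cong H^aT_0(G)\cong H^a(C\otimes_AG).$$

The hypothesis and the spectral sequence

$$\operatorname{Ext}^a_X(\mathcal H^{-b}E,f^!A)\Rightarrow\operatorname{Ext}^{a+b}_{X'}(E,f'^!A)$$

show that $C$ has finitely generated cohomology. Thus $C$ is admissible. Put $\Phi'=\Phi_{f'}(G_\bullet)$. By Proposition 3.1, $\operatorname{RHom}(E,\Phi')=0$.

We have $i^!\Phi'=\Phi$. So $\operatorname{RHom}(i_*H,\Phi')$ lies in degrees $\ge m$ for every coherent sheaf $H$ on $X$. Since $\Phi'$ is bounded below, it follows that $\operatorname{RHom}(\tau^{\le-1}E,\Phi')$ lies in degrees $\ge m+1$. The triangle $\tau^{\le-1}E\to E\to i_*F$ now gives

$$\operatorname{Ext}^m(F,\Phi)\cong\operatorname{Ext}^m(E,\Phi')=0,$$

a contradiction. ∎

**Proof of (c)⇒(b).** Choose a smooth surjection $V=\operatorname{Spec}A\to Y$. For $F$ coherent on $X_V$, the complex $\mathcal Hom(F,f_V^!A)$ lies in $D^+_{\rm coh}$. Its hypercohomology is finitely generated, because $f_V$ is cohomologically proper. Apply Proposition 4.3, Lemma 4.2(3) and Lemma 4.1.

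**Proof of (b)⇒(a).** We prove that $f_*E\in D^+_{\rm coh}$ for coherent $E$, by Noetherian induction on the support of $E$. Filtering $E$, we may assume that it is a sheaf on an integral closed substack $Z$, and that the claim holds for sheaves with smaller support.

Call a complex in $D^+_{\rm coh}(Z)$ *negligible* if it vanishes at the generic point. By induction and the hypercohomology spectral sequence, negligible complexes have direct image in $D^+_{\rm coh}$.

Let $Y'$ be the reduced closure of $f(Z)$, and let $h:Z\to Y'$ be the induced map. By Lemmas 4.1 and 4.2, $h$ satisfies duality. Put $\omega=h^!\mathcal O_{Y'}$.

Generically, $\omega$ is a line bundle in a single degree $e$. To see this, apply (3) to $h$ at a generic point $\eta$ of a chart $U$. Its image in $V$ lies over the generic point of the reduced stack $Y'$, so it is a regular point of $V$. Hence the local ring $R$ of $\mathbb A^n_V$ at $\eta$ is regular, with residue field $\kappa=\mathcal O_{U,\eta}$. Finally, $\operatorname{RHom}_R(\kappa,R)$ is a shift of $\kappa$.

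Put $L=\mathcal H^e\omega$ and $F=\mathcal H^0\mathcal Hom(E,L)$. Each map in

$$\mathcal Hom(F,\omega)\leftarrow\mathcal Hom(F,\tau^{\le e}\omega)\to\mathcal Hom(F,L)[-e]\leftarrow E[-e]$$

has negligible cone. By (2), $h_*\mathcal Hom(F,\omega)\simeq\mathcal Hom(h_!F,\mathcal O_{Y'})$ lies in $D^+_{\rm coh}$. Hence so does $h_*E$.

**Proof of (a)⇒(c) when $Y$ has quasi-affine diagonal.** Choose a smooth surjection $V=\operatorname{Spec}A\to Y$. For $F$ coherent on $X$, flat base change gives

$$\operatorname{RHom}(F_V,f_V^!A)=R\Gamma\big(V,f_*\mathcal Hom(F,f^!\mathcal O_Y)|_V\big).$$

This has finitely generated cohomology by (a).

The map $v':X_V\to X$ is quasi-affine, so the underived counit $v'^*v'_*H\to H$ is surjective for every quasi-coherent $H$. Thus every coherent $H$ on $X_V$ is a quotient of some $F_V$ with $F$ coherent, and has a left resolution by such sheaves. Since $f_V^!A$ is bounded below, the resulting spectral sequence shows that each $\operatorname{Ext}^i(H,f_V^!A)$ is finitely generated. By Proposition 4.3, $f_V$ has (P).

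Given a Noetherian $Y'\to Y$, choose an affine smooth cover $V'\to Y'$ whose map to $Y$ lifts to $V$. By Lemma 4.2(2) and (3), first $f_{V'}$ and then $f_{Y'}$ have (P). By (b)⇒(a), $f_{Y'}$ is cohomologically proper. This completes the proof of Theorem B. ∎

**Remark.** Some hypothesis on $Y$ is needed for (a)⇒(c). Let $G$ be the extension of a complex elliptic curve $E$ by $\mathbb G_m$ defined by a nontorsion $L\in\operatorname{Pic}^0E$. Then

$$R\Gamma(G,\mathcal O)=\bigoplus_{n\in\mathbb Z}R\Gamma(E,L^n)=R\Gamma(E,\mathcal O).$$

So $\operatorname{Spec}\mathbb C\to BG$ is cohomologically proper. Its base change $G\to\operatorname{Spec}\mathbb C$ is not, since $G$ contains $\mathbb G_m$ as a closed subscheme.

## 5. Proper morphisms

**Lemma 5.1.** Suppose that the diagonal of $f$ is $\mathcal D$-proper. Let $p:Z\to X$ be such that $p$ and $fp$ are $\mathcal D$-proper. Then $N^\blacksquare$ is invertible on $p_*K$ for every $K\in\mathcal D(Z)$.

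*Proof.* Let $q:X\times_YZ\to Z$ be the projection. Consider the exchange maps

$$f^\blacksquare_!\mathrm{pr}_{1*}(1\times p)_*\to f_*\mathrm{pr}^\blacksquare_{2!}(1\times p)_*\to f_*p_*q^\blacksquare_!.$$

The second map is invertible by (F3) for $p$, and the composite is invertible by (F3) for $fp$. Hence the first is invertible. Evaluate it on $(p,1)_*K$, whose image under $(1\times p)_*$ is $\Delta_*p_*K$. ∎

Now let $X$ be proper over a Noetherian affine scheme $Y$. By Olsson's Chow lemma [Ol, Theorem 1.1], there is a proper surjection $p:Z\to X$ from a projective $Y$-scheme. Put

$$R=p_*\mathcal O_Z,\qquad I=\operatorname{fib}(\mathcal O_X\to R),\qquad Q_n=\operatorname{cone}(I^{\otimes n}\to\mathcal O_X).$$

These complexes are pseudo-coherent. The complex $Q_n$ has a finite filtration with graded pieces $R\otimes I^{\otimes j}$ for $0\le j<n$.

For a proper surjection of Noetherian schemes, the corresponding map $I^{\otimes r}\to\mathcal O$ is null for some $r$ [BS, Proposition 11.25]. The same therefore holds for our $I$ after pullback to an affine smooth cover $U\to X$. Indeed, dominate the algebraic space $Z\times_XU$ by a scheme proper over $U$; then $I|_U\to\mathcal O_U$ factors through the analogous map for that scheme. Consequently there is an $r$ such that, for all $F\in D^+(X)$ and $n\ge0$,

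$$\mathcal Hom(I^{\otimes n},F)\to\mathcal Hom(I^{\otimes(n+r)},F)\quad\text{is zero on cohomology sheaves.}\tag{8}$$

**Lemma 5.2.** In this situation, suppose that the diagonal of $f$ is $\mathcal D$-proper. If $P$ is perfect and compact in $D(X)$, then $N^\blacksquare$ is invertible on $P\otimes K$ for every $K\in\mathcal D(X)$.

*Proof.* The map $fp$ is $\mathcal D$-proper by (S3). So is $p$, since it factors as $Z\to X\times_YZ\to X$, a base change of the diagonal followed by a base change of $fp$.

By (8), $\operatorname{colim}_n\mathcal Hom(I^{\otimes n},P)=0$. By compactness, $P\to\mathcal Hom(I^{\otimes n},P)$ is null for some $n$. Equivalently, $I^{\otimes n}\otimes P\to P$ is null. Hence $P\otimes K$ is a retract of $Q_n\otimes P\otimes K$. By the projection formula, the latter has a finite filtration with pieces $p_*p^*(I^{\otimes j}\otimes P\otimes K)$. Apply Lemma 5.1. ∎

**Lemma 5.3.** Let $f$ be a proper morphism of Noetherian stacks. Its diagonal is $\mathcal D$-proper. If $f$ is representable, or more generally tame, then $f$ is $\mathcal D$-proper.

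*Proof.* First let $f$ be representable. We may assume $Y$ affine. The diagonal is a closed immersion and $\mathcal O_X$ is compact. So $f$ is $\mathcal D$-proper by Lemma 5.2 and (F3).

For general $f$, the diagonal is a proper representable map to the ordinary fibre product, followed by a closed immersion into the derived one. It is therefore $\mathcal D$-proper.

If $f$ is tame and $Y$ is affine, then $X$ has finite cohomological dimension, so $\mathcal O_X$ is compact [HR, Lemma 4.5]. Lemma 5.2 applies again. ∎

Together with Lemma 2.1(2), this completes the proof of Theorem A(1).

### Proof of Theorem C

The functor $f_!$ exists by Theorem B. For $F\in D^+(X)$, the target of $N^\blacksquare_F$ lies in $D^+(Y)$. By Lemma 4.1 it factors uniquely as

$$f_!^\blacksquare F\xrightarrow{\rho}f_!F\xrightarrow{N_F}f_*F.$$

If $N_F^\blacksquare$ is invertible, then $f_!^\blacksquare F$ is discrete. Then $\rho$ is invertible, and hence so is $N_F$. By Lemma 5.3 this proves the assertion for tame $f$. From now on $Y$ is affine.

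**Part 1.** If $P$ is compact, apply Lemma 5.2. Conversely, suppose that $N_{P\otimes F}$ is always invertible. By (7), there is an integer $c$ with $H^i(X,P\otimes F)=0$ for all $i>c$ and all quasi-coherent sheaves $F$. For perfect $P$ this condition is equivalent to compactness ([HR, Lemma 4.5], [HL, Lemma 4.1]).

For $P=\mathcal O_X$ the condition says that $X$ has finite cohomological dimension. For a separated stack this is equivalent to tameness, by a result of Rydh proved in [Ne, §1].

**Part 2.** By Lemmas 5.1 and 5.3, $N$ is invertible on $\mathcal T$. We first prove:

$(*)$ *For every $F\in D^b_{\rm coh}(X)$ there is a map $E\to F$, with $E\in\mathcal T$, that is surjective on all cohomology sheaves.*

Call $G\in D^+_{\rm coh}(X)$ *approximable* if for every $m$ there is a map $E\to G$ with $E\in\mathcal T$ and cone in $D^{\ge m}$. If $H\in D^+_{\rm coh}(Z)$, then $p_*H$ is approximable, using $p_*\tau^{<m}H$.

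Approximable objects are closed under shifts and cones. Indeed, given $G\to G'$, first choose an approximation $E\to G$. Then choose $E'\to G'$ whose cone lies in degrees above the cohomology of $E$. The map $E\to G'$ lifts to $E'$, and $\operatorname{cone}(E\to E')$ approximates $\operatorname{cone}(G\to G')$ as closely as desired.

The complex $\mathcal Hom(Q_r,F)$ has a finite filtration with pieces

$$\mathcal Hom(R\otimes I^{\otimes j},F)\simeq p_*p^!\mathcal Hom(I^{\otimes j},F).$$

It is therefore approximable. By (8) with $n=0$, the map $\mathcal Hom(Q_r,F)\to F$ is surjective on cohomology sheaves. Since $F$ is bounded, a sufficiently close approximation proves $(*)$.

The ∞-category $\mathcal T_{/F}$ is filtered. We claim that

$$\operatorname*{colim}_{(E\to F)\in\mathcal T_{/F}}E\simeq F\quad\text{in }D(X).\tag{9}$$

Let $E\to F$ have cone $K$. Apply $(*)$ to get $E'\to K$, and put $E''=F\times_KE'$. This is an extension of $E'$ by $E$, so it lies in $\mathcal T$. The transition map from $K$ to $\operatorname{cone}(E''\to F)=\operatorname{cone}(E'\to K)$ is zero on cohomology sheaves. So the colimit of the cones vanishes, which proves (9).

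Since $f_!$ preserves colimits and $N$ is invertible on $\mathcal T$, formula (9) identifies $N_F$ with

$$\operatorname*{colim}_{\mathcal T_{/F}}R\Gamma(X,E)\to R\Gamma(X,F).$$

Its cone is $\operatorname{colim}_{\mathcal T_{/F}}\operatorname{RHom}(\mathcal O_X,\operatorname{cone}(E\to F))$. This is the mapping complex from $\mathcal O_X$ to $F$ in the Verdier quotient $D^b_{\rm coh}(X)/\mathcal T$ [NS, Theorem I.3.3]. ∎
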